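\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Density of stable ergodicity for pairs]{Density of robust transitivity and stable ergodicity for pairs of conservative diffeomorphisms}
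\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any closed connected manifold of dimension $d\geq 2$, we show that a $C^1$-open and $C^\infty$-dense set of pairs of symplectic, or volume-preserving, diffeomorphisms are expanding on average and have a spectral gap on $L^2$. These pairs are stably ergodic and robustly transitive, which proves a conjecture of Dolgopyat and Krikorian. For a generic pair, the volume is the only stationary measure and every orbit of the semigroup is dense.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

KAM tori prevent an open set of smooth conservative diffeomorphisms from being ergodic. An orbit which may choose between two maps at each step meets no such evident obstacle, because the tori of one map need not be invariant under the other. This is the principle behind diffusion along normally hyperbolic laminations, where the dynamics is modelled on a skew-product over a shift, or on an iterated function system \cite{Mo02,LC07}. Nassiri and Pujals \cite{NP12}, Barrientos and Raibekas \cite{BR17} and Paradela \cite{Pa26a} combined it with blenders to obtain large robustly transitive sets. In particular, \cite{BR17} gives on every symplectic manifold an arc of robustly transitive systems issuing from the identity, with a number of generators that depends on the dimension. Here we prove that two generators are enough, and that they can be found near any two given maps.

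Dolgopyat and Krikorian \cite{DK07} conjectured that stable ergodicity is dense among tuples of volume-preserving diffeomorphisms. They proved stable ergodicity for rotations of even-dimensional spheres that generate a dense subgroup; see also \cite{Zh19}. On surfaces, Koropecki and Nassiri \cite{KN10} showed by two-dimensional topological methods that a generic pair is transitive. Much of the recent work assumes a uniform expansion condition, which leads to measure rigidity \cite{BRH17,Ch20} and, as DeWitt and Dolgopyat showed, to spectral gaps and mixing \cite{DD24,DD25}. This condition is also conjectured to be dense among pairs; see \cite{DD25} and the discussion in \cite{Pa26b}. It is known to be attainable inside any open set of diffeomorphisms if the number of generators is left unrestricted \cite{Po22,ES23}.

Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $\omega$ be a volume form or a symplectic form on $M$. We call a diffeomorphism \emph{conservative} if it preserves $\omega$, and write $\vol$ for the associated probability measure. Fix $k\geq2$, and let $\D^r$ be the space of tuples $f=(f_1,\dots,f_k)$ of conservative $C^r$-diffeomorphisms. For a word $w=w_1\dots w_n$ in the letters $1,\dots,k$, put $f_w=f_{w_n}\circ\dots\circ f_{w_1}$. The average over all words of length $n$ is denoted by $\EE_n$, and
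\[
P_fu=\frac1k\sum_{i=1}^k u\circ f_i .
\]
A probability measure is \emph{stationary} if it is fixed by the dual of $P_f$. Diffeomorphisms act on $TM$ by the derivative and on $T^*M$ by its inverse transpose. If $E$ is one of these bundles, $f$ is \emph{expanding on average on $E$} if, for some $n$,
\[
\EE_n\log|f_wv|>0\qquad\text{for every unit vector } v\in E.
\]
This condition is $C^1$-open. Our main result is the following.

\begin{mainthm}\label{thmA}
There is an open set $\mathcal U\subset\D^1$ such that $\mathcal U\cap\D^r$ is dense in $\D^r$ for every $1\le r\le\infty$, and every $f\in\mathcal U$ has these properties:
\begin{enumerate}[leftmargin=0.8cm,itemsep=0.1cm]
\item $f$ is expanding on average on $TM$ and on $T^*M$;
\item there are $C>0$ and $\theta<1$ such that
\[
\Big\|P_f^nu-\int u\,d\vol\Big\|_{L^2}\le C\theta^n\|u\|_{L^2}\qquad\text{for all } u\in L^2(M),\ n\ge0;
\]
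\item the one-step skew-product over the full shift with fiber maps $f_1,\dots,f_k$ is mixing for the product of the uniform Bernoulli measure and $\vol$;
\item if $f\in\D^2$ and $g$ is any tuple of diffeomorphisms $C^2$-close to $f$, conservative or not, then every measurable set $A$ with $g_i(A)\subset A$ for all $i$ has volume $0$ or $1$. In particular, the semigroup generated by $g$ is transitive.
\end{enumerate}
\end{mainthm}

Taking $k=2$, this settles both conjectures mentioned above. No domination or closeness to isometries is assumed. On a residual set we can also describe every orbit.

\begin{mainthm}\label{thmB}
Let $2\le r\le\infty$. For every $f$ in a residual subset of $\D^r$ and every continuous function $u$, the sequence $P_f^nu$ converges uniformly to $\int u\,d\vol$. Consequently $\vol$ is the only stationary measure, and for every $x\in M$ almost every random orbit of $x$ is equidistributed. In particular, the semigroup generated by $f$ acts minimally.
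\end{mainthm}

We do not prove that the conclusion of Theorem~\ref{thmB} holds on an open set.

The proofs use no blenders. A $C^s$-small perturbation in a ball of radius $\delta$ moves points by about $\delta^s$. This polynomial cost is paid for by the exponential number of words. If the orbit of a word visits a ball exactly once, a random perturbation in that ball spreads its endpoint, and the remaining maps cannot concentrate it again because they preserve the volume. We show that, after a preliminary perturbation, all but an exponentially small proportion of the words of length $n$ have such a ball of radius $e^{-\sqrt n}$, whatever the starting point. This gives a nearly optimal non-concentration estimate at exponentially small scales, for points and for derivatives. Expansion on average follows from it.

Several ingredients have a history. Perturbing at non-recurrent points of an orbit, by induction on its length, is the strategy of Kaloshin and Hunt \cite{KH07}. Many independent local perturbations are used to obtain transversality at every point by Tsujii \cite{Ts05}. The route from the absence of short relations to non-concentration and then to a spectral gap is modelled on Bourgain and Gamburd \cite{BG08}. Finally, the passage from expansion on $T^*M$ to an essential spectral gap is due to DeWitt and Dolgopyat \cite{DD25}; we include a proof of the version we need.

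In \S\ref{s:prelim} we introduce labelled graphs and random perturbations. In \S\ref{s:nc} we prove that generic tuples are non-concentrating, and in \S\ref{s:exp} that such tuples are expanding on average. Theorems~\ref{thmA} and~\ref{thmB} are deduced in \S\ref{s:gap}.

\section{Graphs and random perturbations}\label{s:prelim}

Unless otherwise stated, $2\le r\le\infty$. Fix a Riemannian metric whose volume is $\vol$, and a finite atlas of charts in which $\omega$ is the standard constant form, each extending to a larger such chart. Let $G$ be the linear group preserving this form, that is, $\mathrm{SL}(d,\R)$ or $\mathrm{Sp}(d,\R)$, and let $\mathfrak g$ be its Lie algebra.

\subsection{Bundles}
Let $F$ be the principal $G$-bundle of frames in which $\omega$ is standard. The letter $N$ will stand for one of the four manifolds
\[
M,\qquad \PP(TM),\qquad \PP(T^*M),\qquad F.
\]
A conservative $C^2$-diffeomorphism $h$ lifts to a $C^1$-diffeomorphism of $N$, also denoted by $h$. We give $\PP(E)$ the product of $\vol$ and the rotation-invariant measure on the fibers. Then
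\begin{equation}\label{e:jac}
\Jac h([v])=(|hv|/|v|)^{-d}.
\end{equation}
We give $F$ the product of $\vol$ and the Haar measure. Lifts preserve this volume and commute with the right action of $G$. We also choose a $G$-invariant Riemannian metric on $F$. In coordinates $(x,A)$ it is comparable with $|dx|^2+|dA\,A^{-1}|^2$.

Since $F/G$ is compact, the following holds in all four cases. Balls of small radius $\sigma$ have volume comparable with $\sigma^{\dim N}$, and large balls grow at most exponentially. The lifts and the logarithms of their Jacobians are Lipschitz, uniformly in a $C^2$-neighborhood of $h$.

\subsection{Labelled graphs}
By a \emph{graph} we mean a finite connected oriented graph $\Gamma$ in which each edge $e$ has a label $i(e)\in\{1,\dots,k\}$. Its initial and terminal vertices are $e^-$ and $e^+$. The \emph{rank} of $\Gamma$ is the rank of $\pi_1(\Gamma)$. A \emph{cycle} is an embedded circle, regardless of orientations.

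A graph is \emph{folded} if two distinct edges with the same label never have the same initial vertex or the same terminal vertex. Any graph can be folded by successively identifying such pairs of edges \cite{St83}. In a folded graph a path without backtracking reads a reduced word in the free group on $k$ letters, so $\pi_1(\Gamma)$ embeds in that group. Hence:
\begin{enumerate}[label=(G\arabic*),leftmargin=1.1cm]
\item\label{G1} if a folded graph of rank at least two has a label-preserving morphism to a graph $\Gamma'$, then $\Gamma'$ has rank at least two.
\end{enumerate}

\begin{defi}[realizations]
A \emph{$\sigma$-realization} of $\Gamma$ for the tuple $f$ is a family of points $x_p\in M$, indexed by the vertices, such that
\[
\dist\big(f_{i(e)}(x_{e^-}),x_{e^+}\big)\le\sigma\qquad\text{for every edge }e.
\]
The tuple is \emph{$(m,\sigma)$-separated} if no folded graph of rank at least two with at most $m$ edges has a $\sigma$-realization.
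\end{defi}

Two vertices identified by a fold have points at distance $O(\sigma)$. Keeping one of these points multiplies the error by a constant, and there are at most as many folds as edges. Thus, with $C$ depending only on the Lipschitz constants of the $f_i^{\pm1}$:
\begin{enumerate}[label=(G\arabic*),leftmargin=1.1cm,start=2]
\item\label{G2} let a graph with at most $m$ edges have a $\sigma$-realization. Glue any pairs of vertices whose points are within distance $\sigma$, and then fold. The resulting graph has a $C^m\sigma$-realization.
\end{enumerate}

We need a Kupka--Smale statement for free groups; compare \cite{Ro70}.

\begin{lem}\label{l:KS}
For $f$ in a residual subset of $\D^r$:
\begin{enumerate}[leftmargin=0.8cm]
\item for every $m$ there is $\sigma>0$ such that $f$ is $(m,\sigma)$-separated;
\item for every nontrivial element $u$ of the free group, the derivative of $f_u$ does not have the eigenvalue $1$ at any fixed point.
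\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma$ be folded, with $V$ vertices and $V'$ edges, and consider configurations $(x_p)$ of distinct points. They form a manifold of dimension $dV$. Edges with the same label start at distinct points. So, near any configuration, the $1$-jets of $f_{i(e)}$ at $x_{e^-}$ can be varied independently in a finite-dimensional family of conservative perturbations.

Being a $0$-realization is a condition of codimension $dV'$ on the points and jets. If the rank is at least two, this exceeds $dV$. If $\Gamma$ is a cycle then $V'=V$, and requiring the derivative around the cycle to have a given root of unity as an eigenvalue adds a proper algebraic condition. In both cases the offending parameters form a null set, by a dimension count for $C^1$ maps. Exhausting the configurations by compact sets, we exclude all these events on a residual set.

An arbitrary $0$-realization factors through its image, which is a folded graph realized by distinct points. By \ref{G1}, no folded graph of rank at least two has a $0$-realization, and (1) follows by compactness. In (2) we may take $u$ cyclically reduced. The image of the closed path of a fixed point has rank one and no vertex of degree one. So it is a cycle, around which the path winds some number of times. This gives (2).
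\end{proof}

\subsection{Random perturbations}\label{ss:noise}
Fix an integer $s\ge2$ and put $R=s+d+3$. For small $\delta>0$ let $\eps=\delta^R$, and let $\mathcal C$ be a maximal $\delta$-separated subset of $M$. It has $O(\delta^{-d})$ points. Let $\mathfrak a=\mathfrak g\ltimes\R^d$ be the Lie algebra of affine conservative vector fields.

For $c\in\mathcal C$ take a chart around $c$. Given $a\in\mathfrak a$, we cut off a primitive of $\iota_a\omega$. This yields a conservative vector field which is supported in $B(c,5\delta)$, equals $a$ on $B(c,4\delta)$, and has $C^s$ norm $O(\delta^{-s-1}|a|)$. Let $\psi_c(a)$ be its time-one map.

\begin{defi}[random perturbation]
Let $a_{i,c}$, for $1\le i\le k$ and $c\in\mathcal C$, be independent and uniformly distributed in the $\eps$-ball of $\mathfrak a$. Let $\psi_i$ be the composition of the maps $\psi_c(a_{i,c})$ in a fixed order. The tuple $g=(f_i\circ\psi_i)_i$ is the \emph{random perturbation of $f$ at scale $\delta$}. We call $\psi_c(a_{i,c})$ its \emph{factor} $(i,c)$.
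\end{defi}

\begin{lem}\label{l:noise}
If $\delta$ is small, the following holds, uniformly for $f$ in a small $C^2$-open set.
\begin{enumerate}[leftmargin=0.8cm]
\item Every $\psi_i$ is $\delta$-close to the identity in the $C^s$ topology.
\item If $\dist(x,c)>6\delta$, omitting the factor $(i,c)$ does not change $g_i$ near $x$.
\item Let $\xi\in N$ lie over a point within $2\delta$ of $c$. Conditionally on all factors other than $(i,c)$, the law of $g_i(\xi)$ has density at most $C\eps^{-\dim N}$.
\end{enumerate}
\end{lem}

\begin{proof}
The $C^s$ norms of all the vector fields add up to $O(\delta^{R-s-1-d})=O(\delta^2)$. So every partial composition is $\delta$-close to the identity, which gives (1) and (2).

In (3), the factors acting before $(i,c)$ send $\xi$ to a point $\xi'$ over $B(c,3\delta)$, where $\psi_c(a)$ is the affine map $\exp a$. The group $G$ is transitive on the fiber of $N$, so $a\mapsto(\exp a)\xi'$ is a submersion near $0$. This is uniform in $\xi'$, by compactness and, for $N=F$, by equivariance. Hence the image of the uniform measure has density $O(\eps^{-\dim N})$. The remaining factors and $f_i$ together distort the volume by a bounded amount.
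\end{proof}

The symbol $\Prob$ always refers to the variables $a_{i,c}$. For words we speak of proportions.

\section{Non-concentration}\label{s:nc}

Put $\gamma=1/(10\dim F)$ and $\sigma_n=e^{-\gamma n}$. Thus $2^{-n/4}\le\sigma_n^{\dim N}$. Given $\xi\in N$ and a word $w$ of length $n$, write $\xi_t=f_{w_1\dots w_t}(\xi)$. The \emph{tail Jacobians} of $w$ at $\xi$ are the numbers $\Jac f_{w_{t+1}\dots w_n}(\xi_t)$, $0\le t\le n$. We say that $w$ is \emph{$\kappa$-admissible} at $\xi$ if they are all at least $e^{-\kappa n}$. On $M$ and on $F$ every word is admissible.

\begin{defi}[non-concentration]
The tuple $f$ satisfies $\mathrm{NC}(n,\kappa)$ if, for each of the four manifolds $N$ and all $\xi,\zeta\in N$, the words $w$ of length $n$ which are $\kappa$-admissible at $\xi$ and satisfy $\dist(f_w\xi,\zeta)\le\sigma_n$ have proportion at most
\[
e^{2\kappa n}\sigma_n^{\dim N}.
\]
It is \emph{non-concentrating} if for every $\kappa>0$ it satisfies $\mathrm{NC}(n,\kappa)$ for infinitely many $n$.
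\end{defi}

\begin{thm}\label{t:nc}
The non-concentrating tuples contain a residual subset of $\D^r$.
\end{thm}

To prove it we first make Lemma~\ref{l:KS}(1) quantitative. We then deduce that most orbits have a point far from all their other points.

\subsection{Quantitative separation}
A doubly exponential bound will be enough, provided the inner exponent is small.

\begin{prop}\label{p:sep}
Let $\mathcal V\subset\D^r$ be open and nonempty. For arbitrarily large $m$, there is an $(m,\sigma)$-separated tuple in $\mathcal V$ with $\log(1/\sigma)\le2^{m/80}$.
\end{prop}

\begin{proof}
Take $f^0\in\mathcal V$ as in Lemma~\ref{l:KS}. Choose $s\ge 2$ such that $(f_i^0\circ\psi_i)_i\in\mathcal V$ whenever the $\psi_i$ are smooth, conservative and $C^s$-close enough to the identity. With $R$ as in \S\ref{ss:noise}, fix an integer $J$ such that $(10R)^{100}\le2^J$. Call a cycle \emph{short} if it has fewer than $2J$ edges. Constants below may depend on $f^0$, $s$ and $J$.

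By Lemma~\ref{l:KS}(2), every tuple $g$ which is $C^1$-close to $f^0$ has the following property:
\begin{itemize}[leftmargin=0.8cm]
\item[$(*)$] if $u$ is a nontrivial reduced word of length less than $2J$, then $g_u$ has at most $C$ fixed points, and for small $t$ any point moved at most $t$ by $g_u$ is within $Ct$ of one of them.
\end{itemize}

\smallskip
\noindent\emph{Claim. There is $C_0$ with the following property. Let $f$ be $C^2$-close to $f^0$ and $(m,\sigma)$-separated, where $m\ge6J$ and $\sigma\le C_0^{-m}$. Then with positive probability its random perturbation $g$ at scale $\delta=\sigma^2$ is $(m+J,\sigma')$-separated, where $\sigma'=\eps^5=\sigma^{10R}$.}
\smallskip

Start with $m_0=6J$ and a very small $\sigma$, and apply the claim $j$ times. The scales have an arbitrarily small sum, so by Lemma~\ref{l:noise}(1) the tuples remain in $\mathcal V$ and close to $f^0$. We reach $m=(6+j)J$, and $\log(1/\sigma)$ has been multiplied by $(10R)^j\le2^{m/100}$. This proves the proposition.

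To prove the claim, suppose that $g$ is not $(m+J,\sigma')$-separated. Passing to a subgraph, we obtain a folded graph $\Gamma$ of rank two, with no vertex of degree one and at most $m+J$ edges, and a $\sigma'$-realization $(x_p)$ for $g$. This is a $C\delta$-realization for $f$. Hence every connected subgraph of rank two has more than $m$ edges.

Call an edge $e$ \emph{isolated} if $\dist(x_{e^-},x_{\tilde e^-})>10\delta$ for every other edge $\tilde e$ with the same label. Then
\begin{equation}\label{e:few}
\text{fewer than $2J$ edges are not isolated.}
\end{equation}
Otherwise, glue the initial vertices of all offending pairs and fold. Each non-isolated edge is identified with another one, so at most $m$ edges remain. By \ref{G1} and \ref{G2}, the new graph has rank at least two and a $C^m\delta$-realization for $f$. This is impossible, because $C^m\delta\le\sigma$ if $C_0$ is large.

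We now select one or two isolated edges.

\emph{Case 1: $\Gamma$ has no short cycle.} By \eqref{e:few}, the non-isolated edges form a forest. Extend it to a spanning tree, and select the two remaining edges.

\emph{Case 2: $\Gamma$ has a short cycle $\Gamma_1$.} We select one isolated edge $e$ such that every component of $\Gamma\setminus e$ contains a short cycle. To find it, take another cycle $\Gamma_2$. If $\Gamma_2$ has at least $2J$ edges outside $\Gamma_1$, one of them is isolated, and removing it leaves a connected graph containing $\Gamma_1$. If not, $\Gamma_1\cup\Gamma_2$ has fewer than $4J\le m$ edges and so cannot be connected. Then $\Gamma$ consists of two disjoint short cycles joined by an arc of more than $m-4J\ge2J$ edges. We take an isolated edge of this arc.

For each selected edge $e$ choose $c_e\in\mathcal C$ within $\delta$ of $x_{e^-}$. Let $g^\circ$ be obtained from $g$ by omitting the factors $(i(e),c_e)$. By isolation and Lemma~\ref{l:noise}(2), the points $x_p$ satisfy the inequalities of all unselected edges for $g^\circ$ as well.

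We recover these points approximately from $g^\circ$. In Case~1, place a root vertex at a nearest point of a fixed $\sigma'$-net of $M$. There are $O(\sigma'^{-d})$ choices. In Case~2, take in each component a root on a short cycle, and use $(*)$ to place it at a fixed point of the corresponding word of $g^\circ$. There are $O(1)$ choices. In both cases, propagate from the roots along spanning trees of unselected edges, using the maps $(g_i^\circ)^{\pm1}$. We obtain points $y_p$, determined by $g^\circ$ and the choices made, with $\dist(x_p,y_p)\le C^m\sigma'\le\delta$. For each selected edge,
\begin{equation}\label{e:close}
\dist(y_{e^-},c_e)\le2\delta\qquad\text{and}\qquad
\dist\big(g_{i(e)}(y_{e^-}),y_{e^+}\big)\le C^m\sigma'.
\end{equation}
If two selected edges $e\neq\tilde e$ have the same label, then also $\dist(y_{e^-},c_{\tilde e})>8\delta$.

Now fix the graph, the selected edges, the points $c_e$ and the choices for the roots, and condition on $g^\circ$. By Lemma~\ref{l:noise}(2), each event \eqref{e:close} involves only its own omitted factor. By Lemma~\ref{l:noise}(3), it has probability at most $C^m(\sigma'/\eps)^d$. There are at most $C^m$ graphs with selected edges, since $\Gamma$ is a union of at most three arcs. So the probability that $g$ is not $(m+J,\sigma')$-separated is at most
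\[
C^m\Big(\delta^{-2d}\sigma'^{-d}(\sigma'/\eps)^{2d}+\delta^{-d}(\sigma'/\eps)^d\Big)\le 2C^m\delta^d.
\]
This is less than one if $C_0$ is large.
\end{proof}

\subsection{Isolated times}
Given a large $m$, set
\begin{equation}\label{e:param}
\ell=\lfloor m/3\rfloor,\qquad n=\ell\,2^{\lfloor\ell/10\rfloor},\qquad \delta=e^{-\sqrt n}.
\end{equation}
Let $x_0,\dots,x_{n-1}$ be the first $n$ points of the orbit of $x=x_0$ along a word of length $n$, and let $Z\subset M$. A time $t<n$ is \emph{isolated relative to $Z$} if $x_t$ is at distance greater than $10\delta$ from $Z$ and from every $x_{t'}$ with $t'\ne t$, $t'<n$.

\begin{lem}\label{l:iso}
Let $g$ be $(m,\sigma/2)$-separated with $\log(1/\sigma)\le2^{m/80}$, where $m$ is large in terms of the Lipschitz constants of the $g_i^{\pm1}$. Let $x\in M$, and let $Z$ have at most $n^2$ points. Then the words of length $n$ with no isolated time relative to $Z$ have proportion at most $2^{-n/4}$.
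\end{lem}

\begin{proof}
Since $\sqrt n\ge2^{m/60}$, we have $C^m\delta<\sigma/2$ for any fixed $C$ when $m$ is large. We first prove two facts about words of length $\ell$ acting on an arbitrary point $y$.

\emph{(a) At most two of them send $y$ into a given ball of radius $20\delta$.} Suppose that three do. Form the three paths, glue their initial vertices and their terminal vertices, and fold. By \ref{G2} and separation, the result has rank at most one. It contains three distinct paths without backtracking which have the same length and the same endpoints. This is impossible: in a graph with at most one cycle, such a path is determined by its endpoints, its length and its direction around the cycle.

\emph{(b) At most one of them has an orbit $y_0=y,\dots,y_\ell$ with $\dist(y_\ell,y_j)\le20\delta$ for some $j<\ell$.} Given two such words, form the two paths from a common vertex, glue the end of each one to its corresponding earlier vertex, and fold. Again the rank is at most one. Each path ends with a nontrivial positively oriented closed path. So the unique cycle is consistently oriented, and both paths end on it. Each path must go straight to the cycle and then follow its orientation. As they have the same length, the words coincide.

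Call $t$ a \emph{repeat} if $x_t$ is within $20\delta$ of $Z\cup\{x_{t'}:t'<t\}$. Let $t\ge\ell$ and fix the first $t-\ell$ letters. By (a) and (b), at most $2(n^2+n)+1\le2^{\ell/3}$ choices of the next $\ell$ letters make $t$ a repeat. Their proportion is at most $2^{-2\ell/3}$.

Suppose that there is no isolated time. If $t$ is not a repeat, then $x_t$ is within $10\delta$ of a later point $x_{t'}$, and $t'$ is a repeat. Different non-repeats give different $t'$, as their points are more than $20\delta$ apart. So there are at least $n/2$ repeats. Some residue class modulo $\ell$ therefore contains at least $n/(2\ell)-1$ repeats $t\ge\ell$. Choose the class and these times, and condition successively. The proportion in question is at most
\[
\ell\,2^{n/\ell}\,2^{-\frac{2\ell}{3}\left(\frac n{2\ell}-1\right)}\le2^{-n/4}.\qedhere
\]
\end{proof}

\subsection{Generic non-concentration: proof of Theorem~\ref{t:nc}}
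The failure of $\mathrm{NC}(n,\kappa)$ is a closed condition on $f$. Indeed, there are finitely many sets of words, the conditions on each word are closed, and by equivariance $\xi$ and $\zeta$ may be confined to compact sets. We will show that, for every $n_0$, the tuples satisfying $\mathrm{NC}(n,\kappa)$ for some $n\ge n_0$ are dense. The proof gives this simultaneously for all $\kappa\ge n^{-1/3}$, which is again an open condition: the same compactness argument applies, because $\mathrm{NC}(n,\kappa)$ is vacuous for $\kappa\ge1$. Intersecting over $n_0$ then yields the theorem.

Given an open set of $\D^r$, choose a smaller open set $\mathcal V$ and an integer $s$ such that random perturbations of tuples in $\mathcal V$, at small scales, stay in the given set and have uniform $C^2$ bounds. Take $f\in\mathcal V$ and a large $m$ from Proposition~\ref{p:sep}. Define $n$ and $\delta$ by \eqref{e:param}, and let $g$ be the random perturbation of $f$ at scale $\delta$. Every outcome is $(m,\sigma/2)$-separated, so Lemma~\ref{l:iso} applies to it.

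Fix $N$, points $\xi,\zeta\in N$ and an integer $0\le b\le n+2$. Say that a word $w$ of length $n$ \emph{hits} if $\dist(g_w\xi,\zeta)\le3\sigma_n$ and its tail Jacobians at $\xi$ are at least $e^{-b}$. Let $p=p(g)$ be the proportion of words that hit. A list of words $w^1,\dots,w^j$, with $j\le n$, is \emph{successful} if each word hits and has an isolated time relative to the orbits of the preceding words. Here orbits are projected to $M$ and taken at times $0,\dots,n-1$.

Fix a list, and let $S_j$ be the event that its first $j$ words form a successful list. We claim that
\begin{equation}\label{e:step}
\Prob(S_j)\le\Theta\Prob(S_{j-1}),\qquad
\Theta=Cn\delta^{-d}\eps^{-\dim N}e^{b}\sigma_n^{\dim N}.
\end{equation}
It is enough to consider the part of $S_j$ on which a given time $t$ is isolated for $w=w^j$, with $x_t$ within $\delta$ of a given $c\in\mathcal C$. There are $O(n\delta^{-d})$ pairs $(t,c)$. Let $g^\circ$ be $g$ without the factor $(w_{t+1},c)$. All other points of the $j$ orbits are more than $9\delta$ from $c$, so $g$ and $g^\circ$ agree near them. This has three consequences.
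\begin{itemize}[leftmargin=0.6cm]
\item[-] The list $w^1,\dots,w^{j-1}$ is successful for $g^\circ$, and its $g^\circ$-orbits stay more than $9\delta$ from $c$. This event depends only on $g^\circ$ and is contained in $S_{j-1}$.
\item[-] The point $\xi_t$ is determined by $g^\circ$.
\item[-] The point $g_{w_{t+1}}(\xi_t)$ belongs to the set of points which $g^\circ_{w_{t+2}\dots w_n}$ sends within $3\sigma_n$ of $\zeta$ with Jacobian at least $e^{-b}$. This set depends only on $g^\circ$, and its volume is at most $Ce^{b}\sigma_n^{\dim N}$.
\end{itemize}
Conditioning on $g^\circ$ and applying Lemma~\ref{l:noise}(3) gives \eqref{e:step}.

Hence the expected proportion of successful lists of $n$ words is at most $\Theta^n$. On the other hand, suppose $p\ge2\cdot2^{-n/4}$. By Lemma~\ref{l:iso}, every successful list of fewer than $n$ words can be extended by a proportion at least $p/2$ of the words. So successful lists of $n$ words have proportion at least $(p/2)^n$. Markov's inequality gives
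\begin{equation}\label{e:markov}
\Prob\Big(p\ge\max\{2\cdot2^{-n/4},\,2e^{\sqrt n}\Theta\}\Big)\le e^{-n^{3/2}}.
\end{equation}
The maximum here is at most $e^{b+C\sqrt n}\sigma_n^{\dim N}$.

Let $L$ bound the Lipschitz constants of the lifts. Let $\xi$ range over a $\sigma_nL^{-n}$-net of $N$ or, for $N=F$, of a compact set meeting every fiber. Let $\zeta$ range over a $\sigma_n$-net of the region within distance $O(n)$ of these points. There are $e^{O(n)}$ choices of $(N,\xi,\zeta,b)$. Thus for large $n$ some outcome $g$ avoids all the events in \eqref{e:markov}.

Replacing an arbitrary starting point by a nearest net point moves its orbit by at most $\sigma_n$, and changes the logarithms of the tail Jacobians by $O(n\sigma_n)<1$. Given $n^{-1/3}\le\kappa\le1$, take $b=\lceil\kappa n\rceil+1$. The proportion appearing in $\mathrm{NC}(n,\kappa)$ is then at most
\[
e^{\kappa n+2+C\sqrt n}\sigma_n^{\dim N}\le e^{2\kappa n}\sigma_n^{\dim N}.
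\]
This completes the proof. \qed

\section{Expansion on average}\label{s:exp}

\begin{thm}[criterion for expansion]\label{t:exp}
Every non-concentrating tuple $f\in\D^2$ is expanding on average on $TM$ and on $T^*M$.
\end{thm}

Let $E$ be one of these bundles, and suppose that $f$ is not expanding on average on $E$. For every $n$ there is a unit vector $v_n$ with $\EE_n\log|f_wv_n|\le0$. Average the laws of the first $n$ positions of the random orbit of $[v_n]$, pass to a limit, and take an ergodic component. We obtain an ergodic stationary measure $\hat\nu$ on $\PP(E)$ with
\begin{equation}\label{e:chi}
\chi=\int\frac1k\sum_i\log\frac{|f_iv|}{|v|}\,d\hat\nu([v])\le0 .
\end{equation}
Let $\nu$ be its projection to $M$, and let $\lambda$ be the top Lyapunov exponent of the action on $E$ over $\nu$. As determinants equal one, $\lambda\ge0$. We will exclude first $\lambda>0$ and then $\lambda=0$.

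\subsection{Positive exponent}
The following argument is a finite-time form of the H\"older continuity of Oseledets subspaces.

\begin{lem}\label{l:pos}
The exponent $\lambda$ is not positive.
\end{lem}

\begin{proof}
Suppose $\lambda>0$, and let $N=\PP(E)$. Choose $L>1$ such that, in charts, the matrix $A_u(x)$ of the action of $f_u$ on $E_x$ is $L^{|u|}$-Lipschitz in $x$. For large $n$ put $m=\lfloor\gamma n/\log L\rfloor$, so that $L^m\sigma_n\le1$. By the theorems of Birkhoff and Kingman and by Fubini, there is a word $u$ of length $m$ such that
\[
Y=\big\{(x,[v]):\ |A_u(x)v|\le e^{\lambda m/3}|v|,\ \ \|A_u(x)\|\ge e^{2\lambda m/3}\big\}
\]
has $\hat\nu(Y)\ge1/2$.

Consider a $\sigma_n$-ball in $M$ containing a point $x_0$ of the projection of $Y$. Every $(x,[v])\in Y$ over this ball satisfies $|A_u(x_0)v|\le Ce^{\lambda m/3}|v|$. So $[v]$ is within $Ce^{-\lambda m/3}$ of the hyperplane orthogonal to the direction most expanded by $A_u(x_0)$. Therefore $Y$ is covered by $C(e^{-\lambda m/3}+\sigma_n)\sigma_n^{-\dim N}$ balls of radius $\sigma_n$.

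Along almost every random orbit, $\log|v_t|=\chi t+o(t)$. By \eqref{e:jac} and \eqref{e:chi}, for fixed $\kappa>0$ the $\hat\nu$-average of the proportion of words that are not $\kappa$-admissible tends to zero. If $\mathrm{NC}(n,\kappa)$ holds, stationarity thus gives
\[
\tfrac12\le\hat\nu(Y)\le o(1)+Ce^{2\kappa n}\big(e^{-\lambda m/3}+\sigma_n\big).
\]
This is false for small $\kappa$ and large $n$.
\end{proof}

\subsection{Zero exponents}
A word of length $n$ is \emph{$\kappa$-tame} at $x$ if, along every segment of the orbit of $x$, the derivative and its inverse have norm at most $e^{\kappa n}$. From tame words with nearby endpoints we will build elements of the group generated by $f$ which are close to the identity. Their products approximate one-parameter subgroups, as in the theory of non-discrete pseudogroups \cite{Na94}.

\begin{lem}\label{l:loops}
There is $\kappa>0$ with the following property. Let $n$ be large, suppose that $\mathrm{NC}(n,\kappa)$ holds, and put $\sigma=\sigma_n$ and $\rho=\sigma^{1/2}$. Let $x$ be a point of a chart at which at least half of the words of length $n$ are $\kappa$-tame. Then for every $X\in\mathfrak g$ with $\|X\|\le1$ there is $h$ in the group generated by $f$ such that, in the chart,
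\[
h(B(x,\rho))\subset B(x,4\rho)\qquad\text{and}\qquad\|Dh-e^X\|\le\sigma^{1/40}\ \text{ on }B(x,\rho).
\]
\end{lem}

\begin{proof}
Write $a\lesssim b$ if $a\le e^{C\kappa n}b$ for large $n$, where $C$ depends only on $d$. We take $\kappa$ so small that all such factors below are less than $\sigma^{-1/100}$. Put $\tau=\sigma^{1/10}$ and $q=\dim G$, and translate the chart so that $x=0$.

The second derivative of $f_w$ is a sum of $n$ terms, each a product of one bounded second derivative and three derivatives along orbit segments. For a tame word, the usual continuity argument shows that these derivatives remain $\lesssim1$ for orbits starting within $\sigma^{1/4}$ of $x$. Thus $f_w$ has first and second derivatives $\lesssim1$ on $B(x,\sigma^{1/4})$. The same holds for $f_w^{-1}$ on $B(f_wx,\sigma^{1/4})$.

Let $A_w\in G$ be the matrix of $Df_w(x)$ in charts. For tame words $\|A_w^{\pm1}\|\lesssim1$, and this region of $G$ has Haar measure $\lesssim1$. By the pigeonhole principle there is a set $W$ of tame words, of proportion $\gtrsim\sigma^d\tau^q$, and a word $w_0\in W$ such that for all $w\in W$,
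\[
\dist(f_wx,f_{w_0}x)\le\sigma\qquad\text{and}\qquad A_{w_0}^{-1}A_w=e^{X_w},\quad\|X_w\|\le\tau .
\]
Suppose that all $X_w$ lie within $\tau'\ge\sigma$ of a hyperplane of $\mathfrak g$. Then the frames $(f_wx,A_w)$ are covered by $\lesssim\tau^{q-1}\tau'\sigma^{-q}$ balls of radius $\sigma$ in $F$. By $\mathrm{NC}(n,\kappa)$, the proportion of $W$ is $\lesssim\sigma^d\tau^{q-1}\tau'$. Hence $\tau'\gtrsim\tau$. We can therefore choose $X_1,\dots,X_q$ among the $X_w$, each at distance $\gtrsim\tau$ from the span of the preceding ones.

Let $h_1,\dots,h_q$ be the corresponding maps $f_{w_0}^{-1}\circ f_w$. By the bounds on second derivatives, and since $\rho^2=\sigma$,
\begin{equation}\label{e:lin}
|h_j^{\pm1}(z)-e^{\pm X_j}z|\lesssim\sigma,\qquad
\|Dh_j^{\pm1}(z)-e^{\pm X_j}\|\lesssim\rho\qquad\text{for }|z|\le4\rho .
\end{equation}
Expand $\sqrt\tau X$ in the basis $X_1,\dots,X_q$ and round the coefficients. This gives integers $|p_j|\lesssim\tau^{-1/2}$ with $\|\sum p_jX_j-\sqrt\tau X\|\lesssim\tau$. Since $\|p_jX_j\|\lesssim\sqrt\tau$,
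\[
\big\|e^{p_1X_1}\cdots e^{p_qX_q}-e^{\sqrt\tau X}\big\|\lesssim\tau .
\]
Repeat this product $\lfloor\tau^{-1/2}\rfloor$ times. The result consists of $\lesssim\tau^{-1}$ factors $e^{\pm X_j}$, and it differs from $e^X$ by $\lesssim\sqrt\tau$. Every partial product differs by $\lesssim\sqrt\tau$ from some $e^{tX}$ with $0\le t\le1$. In particular, partial products and their inverses have norm less than $3$.

Let $h$ be the same product of the maps $h_j^{\pm1}$. By \eqref{e:lin} and induction on the number of factors, the successive images of $z\in B(0,\rho)$ differ from the linear ones by $\lesssim\sigma/\tau$. This is less than $\rho$, so they remain in $B(0,4\rho)$. Likewise, $Dh(z)$ differs from the matrix product by $\lesssim\rho/\tau$. As $\sqrt\tau=\sigma^{1/20}$ and $\rho/\tau=\sigma^{2/5}$, the lemma follows.
\end{proof}

We also use the invariance principle \cite{Cr90,AV10}, in the following form. \emph{Consider finitely many $C^1$-diffeomorphisms of a closed manifold, chosen independently with positive probabilities. An ergodic stationary measure whose Lyapunov exponents all vanish is invariant under each of them.} The argument below then says that every $e^X$ is an essential value of the derivative cocycle, in the sense of Schmidt \cite{Sc77}.

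\begin{proof}[Proof of Theorem~\ref{t:exp}]
By Lemma~\ref{l:pos}, $\lambda=0$. Since the exponents add up to zero, they all vanish, on $TM$ as well as on $T^*M$. The derivative of the action on $\PP(E)$ is block triangular, and its diagonal blocks are the derivatives on the base and along the fiber. So all exponents of $\hat\nu$ vanish. By the invariance principle, $\hat\nu$ is invariant under the group generated by $f$. Thus every $h$ in this group preserves $\nu$, and the conditional measures $\mu_z$ of $\hat\nu$ on the fibers satisfy
\[
\mu_{h(z)}=Dh(z)_*\mu_z\qquad\text{for $\nu$-almost every }z .
\]
For $E=T^*M$, matrices act here by their inverse transposes.

Take a compact set $K$ inside a chart with $\nu(K)>0$. In the chart, regard $\mu_z$ as a point of the compact space of probability measures on $\PP(\R^d)$, with a fixed metric. Let $\kappa$ be given by Lemma~\ref{l:loops}, and let $n\to\infty$ along times satisfying $\mathrm{NC}(n,\kappa)$. We have three facts.
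\begin{itemize}[leftmargin=0.6cm]
\item[-] For $\nu$-almost every $x$, the proportion of $\kappa$-tame words tends to one, since the exponents vanish.
\item[-] For $\nu$-almost every $x\in K$, the $\nu$-average of $\dist(\mu_z,\mu_x)$ over $z\in B(x,4\rho)$ tends to zero, by Besicovitch's differentiation theorem.
\item[-] The integral $\int_K\nu(B(x,4\rho))/\nu(B(x,\rho))\,d\nu(x)$ is bounded in terms of $d$, as one sees by dividing the chart into cubes of diameter $\rho/2$.
\end{itemize}
So we can choose $x_n\in K\cap\operatorname{supp}\nu$ at which at least half of the words are tame and
\[
\int_{B(x_n,4\rho)}\dist(\mu_z,\mu_{x_n})\,d\nu(z)=o\big(\nu(B(x_n,\rho))\big).
\]
Passing to a subsequence, $\mu_{x_n}$ converges to a probability measure $\mu$.

Fix $X\in\mathfrak g$ with $\|X\|\le1$, and take $h$ from Lemma~\ref{l:loops} at $x_n$. As $h$ preserves $\nu$, the average of $\dist(\mu_z,\mu_{x_n})+\dist(\mu_{h(z)},\mu_{x_n})$ over $B(x_n,\rho)$ tends to zero. Choose $z$ in this ball where the sum is $o(1)$ and $\mu_{h(z)}=Dh(z)_*\mu_z$. In the limit, $(e^X)_*\mu=\mu$.

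Hence $\mu$ is invariant under the connected group $G$. This is impossible. The group $G\cap\mathrm{SO}(d)$ is transitive on $\PP(\R^d)$, so $\mu$ would be the round measure, which is not preserved by non-orthogonal elements of $G$.
\end{proof}

\section{Spectral gap and robust transitivity}\label{s:gap}

Let $\mathcal E\subset\D^1$ be the open set of tuples $f$ such that both $f$ and $f^{-1}=(f_1^{-1},\dots,f_k^{-1})$ are expanding on average on $TM$ and on $T^*M$. Inversion is a homeomorphism of $\D^r$. So by Theorems~\ref{t:nc} and~\ref{t:exp}, $\mathcal E\cap\D^r$ is dense in $\D^r$ for $r\ge2$.

In this section, a tuple \emph{near} $f$ is either conservative and $C^1$-close to $f$ or, when $f\in\D^2$, arbitrary and $C^2$-close to $f$. Convergence of tuples is understood in the same two ways.

\subsection{The essential spectrum}
The next lemma is a version of the theorem of DeWitt and Dolgopyat \cite{DD25}.

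\begin{lem}\label{l:ess}
Let $f\in\mathcal E$. There are $n_0\ge1$ and an orthogonal projection $Q$ of $L^2(M)$ with finite-dimensional kernel such that $\|QP_g^{n_0}Q\|\le3/4$ for all $g$ near $f$.
\end{lem}

\begin{proof}
Let $\Delta\geq0$ be the Laplacian, let $\|u\|_\alpha=\|(1+\Delta)^{\alpha/2}u\|_{L^2}$ be the norm of $H^\alpha$, and write $U_hu=u\circ h$. Let $0<\alpha<1$. If $h\to\mathrm{id}$ in $C^1$, the norms of $U_h$ on $L^2$ and $H^1$ are at most $1+o(1)$. By interpolation and duality, so is the norm of $U_h^*$ on $H^{-\alpha}$. The same bound holds for $U_h=(\Jac h)^{-1}U^*_{h^{-1}}$ on $H^{-\alpha}$, if $h$ is conservative or tends to the identity in $C^2$.

Expansion on $T^*M$ and Taylor's formula in $\alpha$ give $\sup_{|v|=1}\EE_n|f_wv|^{-2\alpha}<1$ for some $n$ and all small $\alpha>0$. This supremum is submultiplicative in $n$. So we can fix $\alpha$ and $n_0$ such that
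\[
\EE_{n_0}|f_wv|^{-2\alpha}\le\tfrac14|v|^{-2\alpha}\qquad\text{for all nonzero }v\in T^*M,
\]
and the same holds for $f^{-1}$.

For each word of length $n_0$, choose a smooth diffeomorphism $h_w$ which is $C^1$-close to $f_w$. The operator $U_{h_w}(1+\Delta)^{-\alpha}U_{h_w}^*$ is pseudodifferential, with principal symbol $(\Jac h_w)^{-1}|h_wv|^{-2\alpha}$. Average these operators and multiply on both sides by $(1+\Delta)^{\alpha/2}$. We get an operator of order zero whose principal symbol, and hence whose essential norm, is less than $1/3$. Let $Q$ be the spectral projection of $\Delta$ onto sufficiently large eigenvalues. Then $\EE_{n_0}\|U_{h_w}^*Qu\|_{-\alpha}^2\le\frac13\|u\|_{-\alpha}^2$.

By the first paragraph, we may replace $h_w$ by $f_w$ at the cost of replacing $1/3$ by $2/5$, provided $h_w$ was chosen close enough. The same argument for $f^{-1}$ gives this bound for $U_{f_w}=U^*_{f_w^{-1}}$. Using the first paragraph once more, for $g$ near $f$,
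\[
\EE_{n_0}\|U_{g_w}^*Qu\|_{-\alpha}^2\le\tfrac12\|u\|_{-\alpha}^2,\qquad
\EE_{n_0}\|U_{g_w}Qu\|_{-\alpha}^2\le\tfrac12\|u\|_{-\alpha}^2 .
\]
Thus $QP_g^{n_0}Q$ has norm at most $2^{-1/2}$ on $H^{\alpha}$ and on $H^{-\alpha}$. Interpolation gives the same bound on $L^2$.
\end{proof}

\begin{lem}[compactness]\label{l:comp}
Let $g^j\to f\in\mathcal E$. Let $u_j\in L^2(M)$ be unit vectors, and suppose that $\|P_{g^j}u_j-z_ju_j\|\to0$ with $|z_j|=1$. Then along a subsequence $z_j\to z$ and $u_j\to u$ in $L^2$, where $P_fu=zu$.
\end{lem}

\begin{proof}
The operators $P_{g^j}$ and their adjoints are uniformly bounded and converge strongly to $P_f$ and $P_f^*$. Take a subsequence with $z_j\to z$ and $u_j\to u$ weakly. Then $P_fu=zu$. The differences $v_j=u_j-u$ tend weakly to zero, and $\|P^{n_0}_{g^j}v_j-z_j^{n_0}v_j\|\to0$. Since $1-Q$ has finite rank, Lemma~\ref{l:ess} gives $\|P_{g^j}^{n_0}v_j\|\le\frac34\|v_j\|+o(1)$. Hence $v_j\to0$.
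\end{proof}

\subsection{Removing eigenfunctions}
For $f\in\mathcal E$ and $|z|=1$, let $V_z(f)$ be the kernel of $P_f-z$ in $L^2(M)$. By strict convexity of the norm,
\[
V_z(f)=\{u:\ u\circ f_i=zu\text{ for all }i\}.
\]
These spaces are mutually orthogonal. Let $V(f)$ be their sum. Lemma~\ref{l:comp} shows that $\dim V(f)$ is finite and upper semicontinuous. Therefore the set
\[
\mathcal U=\{f\in\mathcal E:\ V(f)\text{ consists of the constants}\}
\]
is open in $\D^1$.

\begin{prop}\label{p:dense}
For $2\le r\le\infty$, the set $\mathcal U\cap\D^r$ is dense in $\D^r$.
\end{prop}

\begin{proof}
By semicontinuity, every nonempty open subset of $\mathcal E\cap\D^r$ contains a nonempty open set $\mathcal V$ on which $\dim V$ has a constant value $p$. We show that $p=1$. Take $f\in\mathcal V$ satisfying Lemma~\ref{l:KS}. Then $f_1$ has finitely many periodic points of each period.

If $0\ne u\in V_z(g)$, then $(u/|u|)^j$, extended by zero where $u$ vanishes, belongs to $V_{z^j}(g)$. So for $g\in\mathcal V$ only roots of unity of order at most $p$ occur. By Lemma~\ref{l:comp}, there is $\beta>0$ such that, for each of these finitely many $z$,
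\begin{equation}\label{e:coerc}
\sum_i\|v\circ f_i-zv\|\ge\beta\|v\|\qquad\text{for all }v\perp V_z(f).
\end{equation}
Fix an integer $T>4/\beta^2$. Every point outside a finite set lies in a ball $B$ such that $B,\dots,f_1^{T-1}(B)$ are pairwise disjoint, and so are $f_2(B),\dots,f_1^{T-1}(f_2(B))$. Let $\psi$ be a conservative diffeomorphism supported in $B$. Let $g$ be obtained from $f$ by replacing $f_2$ with $f_2\circ\psi$, and take $\psi$ so close to the identity that $g\in\mathcal V$.

Let $u\in V_z(g)$, and let $v$ be its component orthogonal to $V_z(f)$. Then $v\circ f_i=zv$ for $i\ne2$, and $v\circ f_2-zv$ vanishes outside $B$. In particular, $|v|$ is invariant under $f_1$. By \eqref{e:coerc} and the choice of $B$,
\[
\beta\|v\|\le\|v\,1_{f_2(B)}\|+\|v\,1_B\|\le2T^{-1/2}\|v\|.
\]
Thus $v=0$, and $V_z(g)\subset V_z(f)$ for every $z$. Since $\dim V(g)=\dim V(f)$, these inclusions are equalities.

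It follows that every $u\in V_z(f)$ satisfies $zu=u\circ f_2\circ\psi=zu\circ\psi$. So $u$ is invariant under the flow of every conservative vector field supported in $B$, and is therefore constant almost everywhere on $B$. As $d\ge2$, the complement of a finite set in $M$ is connected. Hence $u$ is constant.
\end{proof}

\subsection{Robust transitivity: proof of Theorem~\ref{thmA}}
The set $\mathcal U$ is open, and it is dense in $\D^r$ for $r\ge2$ by Proposition~\ref{p:dense}. Density in $\D^1$ follows because smooth conservative diffeomorphisms are $C^1$-dense among conservative ones \cite{Ze77,Av10}. Let $f\in\mathcal U$. Item (1) holds by definition.

On the functions of mean zero, $P_f$ is a contraction. Its essential spectral radius is less than one by Lemma~\ref{l:ess}, and it has no eigenvalue of modulus one. So its spectral radius is less than one, which is (2).

For (3), it suffices to consider observables $a(\omega)u(x)$ and $b(\omega)v(x)$, where $a$ and $b$ depend on the symbols $\omega_i$ with $-j\le i<j$. Their correlation at time $n\geq2j$ is a fixed finite linear combination of terms
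\[
\int P_f^{n-2j}(u\circ f_{w'})\cdot(v\circ f_w^{-1})\,d\vol,\qquad |w|=|w'|=j.
\]
By (2), each term tends to $\int u\,d\vol\int v\,d\vol$, and mixing follows.

Suppose that (4) fails. Then there are tuples $g^j\to f$ in $C^2$ and sets $A_j\subset(g^j_i)^{-1}(A_j)$ whose volumes $a_j$ lie in $(0,1)$. The Jacobians tend uniformly to one. Applying this to $A_j$ and to its complement,
\[
\vol\big((g_i^j)^{-1}(A_j)\setminus A_j\big)=o\big(\min\{a_j,1-a_j\}\big).
\]
So the unit vectors $u_j=(1_{A_j}-a_j)/\sqrt{a_j(1-a_j)}$ have mean zero and satisfy $\|P_{g^j}u_j-u_j\|\to0$. Lemma~\ref{l:comp} yields a nonconstant element of $V_1(f)$, a contradiction. Finally, the forward orbit of a nonempty open set is forward invariant and has positive volume. So it has full volume and is dense. \qed

\subsection{Equidistribution: proof of Theorem~\ref{thmB}}
The non-concentrating tuples in $\mathcal U$ contain a residual subset of $\D^r$. Let $f$ be one of them, and let $u$ be a Lipschitz function of mean zero. Let $L>1$ bound the Lipschitz constants of the $f_i$, and put $m=\lfloor\gamma n/(2\log L)\rfloor$. Then $P_f^mu$ oscillates by $O(\sigma_n^{1/2})$ on every ball of radius $\sigma_n$.

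Cover $M$ by such balls with bounded overlap. If $\mathrm{NC}(n,\kappa)$ holds then, for every $x\in M$, the proportion of words of length $n$ sending $x$ into one of these balls $B$ is at most $Ce^{2\kappa n}\vol(B)$. By Theorem~\ref{thmA}(2),
\[
|P_f^{n+m}u(x)|=\big|\EE_n(P_f^mu)(f_wx)\big|
\le Ce^{2\kappa n}\big(\|P_f^mu\|_{L^1}+\sigma_n^{1/2}\big)
\le C'e^{2\kappa n}\big(\theta^m+\sigma_n^{1/2}\big).
\]
For small $\kappa$ the last expression tends to zero. Thus $\sup|P_f^nu|\to0$ along a subsequence, and hence along all $n$, because this supremum is non-increasing. Uniform approximation extends the conclusion to all continuous functions.

In particular, $\vol$ is the only stationary measure. By Breiman's law of large numbers \cite{Br60}, for every $x$ and almost every sequence of letters, every limit of the empirical measures is stationary and so equals $\vol$. Such an orbit is dense, and therefore the semigroup acts minimally. \qed

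\begin{thebibliography}{99}

\bibitem{Av10} A.~Avila. On the regularization of conservative maps. \emph{Acta Math.} 205, 2010.

\bibitem{AV10} A.~Avila and M.~Viana. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.} 181, 2010.

\bibitem{BR17} P.~G. Barrientos and A.~Raibekas. Robustly non-hyperbolic transitive symplectic dynamics. arXiv:1707.06473.

\bibitem{BG08} J.~Bourgain and A.~Gamburd. On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$. \emph{Invent. Math.} 171, 2008.

\bibitem{Br60} L.~Breiman. The strong law of large numbers for a class of Markov chains. \emph{Ann. Math. Statist.} 31, 1960.

\bibitem{BRH17} A.~Brown and F.~Rodriguez Hertz. Measure rigidity for random dynamics on surfaces and related skew products. \emph{J. Amer. Math. Soc.} 30, 2017.

\bibitem{Ch20} P.~N. Chung. Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces. Preprint, 2020.

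\bibitem{Cr90} H.~Crauel. Extremal exponents of random dynamical systems do not vanish. \emph{J. Dynam. Differential Equations} 2, 1990.

\bibitem{DD24} J.~DeWitt and D.~Dolgopyat. Expanding on average diffeomorphisms of surfaces: exponential mixing. Preprint, 2024.

\bibitem{DD25} J.~DeWitt and D.~Dolgopyat. Conservative coexpanding on average diffeomorphisms. Preprint, 2025.

\bibitem{DK07} D.~Dolgopyat and R.~Krikorian. On simultaneous linearization of diffeomorphisms of the sphere. \emph{Duke Math. J.} 136, 2007.

\bibitem{ES23} R.~Elliott Smith. Uniformly expanding random walks on manifolds. \emph{Nonlinearity} 36, 2023.

\bibitem{KH07} V.~Kaloshin and B.~Hunt. Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I. \emph{Ann. of Math.} 165, 2007.

\bibitem{KN10} A.~Koropecki and M.~Nassiri. Transitivity of generic semigroups of area-preserving surface diffeomorphisms. \emph{Math. Z.} 266, 2010.

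\bibitem{LC07} P.~Le Calvez. Drift orbits for families of twist maps of the annulus. \emph{Ergodic Theory Dynam. Systems} 27, 2007.

\bibitem{Mo02} R.~Moeckel. Generic drift on Cantor sets of annuli. \emph{Contemp. Math.} 292, 2002.

\bibitem{Na94} I.~Nakai. Separatrices for non solvable dynamics on $(\mathbb C,0)$. \emph{Ann. Inst. Fourier} 44, 1994.

\bibitem{NP12} M.~Nassiri and E.~R. Pujals. Robust transitivity in Hamiltonian dynamics. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 45, 2012.

\bibitem{Pa26a} J.~Paradela. Robustly transitive behavior in symplectic dynamics. arXiv:2605.15922.

\bibitem{Pa26b} J.~Paradela. Non-local ergodic measures in symplectic dynamics. arXiv:2611.27429.

\bibitem{Po22} R.~Potrie. A remark on uniform expansion. \emph{Rev. Un. Mat. Argentina} 64, 2022.

\bibitem{Ro70} R.~C. Robinson. Generic properties of conservative systems. \emph{Amer. J. Math.} 92, 1970.

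\bibitem{Sc77} K.~Schmidt. \emph{Cocycles on ergodic transformation groups}. Macmillan, 1977.

\bibitem{St83} J.~R. Stallings. Topology of finite graphs. \emph{Invent. Math.} 71, 1983.

\bibitem{Ts05} M.~Tsujii. Physical measures for partially hyperbolic surface endomorphisms. \emph{Acta Math.} 194, 2005.

\bibitem{Ze77} E.~Zehnder. Note on smoothing symplectic and volume-preserving diffeomorphisms. \emph{Lecture Notes in Math.} 597, 1977.

\bibitem{Zh19} Z.~Zhang. On stable transitivity of finitely generated groups of volume-preserving diffeomorphisms. \emph{Ergodic Theory Dynam. Systems} 39, 2019.

\end{thebibliography}
\end{document}
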